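\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{times}
\usepackage{a4wide}
\usepackage{hyperref}

\def \RR {\mathbb R}
\def \EE {\mathbb E}
\def \PP {\mathbb P}
\def \eps {\varepsilon}
\def \vphi {\varphi}
\def \Id {{\rm Id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Testing convexity with polynomially many queries\\ in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Suppose that $A\subseteq \RR^n$ differs from every convex set by a set of Gaussian measure at least $\eps$. We show that $(n/\eps)^{O(1)}$ membership queries suffice to find points of $A$ whose convex hull contains a point outside $A$. Thus convexity can be tested with polynomially many queries, whereas the previous bound for fixed $\eps$ was $2^{\tilde O(\sqrt n)}$. The same holds for every log-concave measure, and for bounded functions on the cube with the $L^1$ distance. The proof rests on a local-to-global theorem: a smooth function whose Hessian is uniformly positive outside a set of small measure coincides with a convex function outside a set whose measure is larger only by a polynomial factor.
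\end{abstract}

\section{Introduction}

A subset of $\RR^n$ is convex when it meets every line in an interval. When $n$ is large, however, a typical line says very little about convexity. Let $V\subseteq \RR^n$ be a subspace of dimension $k=\lfloor n/4\rfloor$, write $P_V$ for the orthogonal projection onto $V$, and consider
\begin{equation}\label{eq:example}
A_V=\big\{x\in \RR^n \, : \, |x|^2-2|P_Vx|^2\le n-2k\big\}.
\end{equation}
In order to make $A_V$ convex, one has to modify it on a set whose Gaussian measure is bounded away from zero. Yet all lines meet $A_V$ in an interval, apart from those in an exponentially small set of directions. Suppose now that we are handed an unknown set which is far from convex, and that we may ask whether points of our choice belong to it. Can we detect that it is not convex with a number of questions that is polynomial in $n$?

\medskip
Let us make the question precise. Given a probability measure $\mu$ on $\RR^n$, we say that a Borel set $A$ is {\it $\eps$-far from convex} if $\mu(A\triangle K)\ge \eps$ for every convex set $K$. A {\it tester} is a randomized algorithm that knows $\mu$ and $\eps$ and makes queries of the form ``is $x\in A$?''. It must accept every convex set with probability at least $2/3$, and reject every set that is $\eps$-far from convex with probability at least $2/3$. A tester is {\it one-sided} if it never rejects a convex set, and {\it non-adaptive} if it selects all of its queries before seeing any answer. We call $\mu$ {\it log-concave} if it has a log-concave density. The main examples are the standard Gaussian measure $\gamma_n$ and the uniform measure on a convex body.

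\begin{theorem}\label{thm:sets}
Let $n\ge 1$, $0<\eps\le 1/2$ and let $\mu$ be a log-concave probability measure on $\RR^n$. Then convexity with respect to $\mu$ admits
\begin{enumerate}
\item[(i)] a one-sided tester that makes at most $(n/\eps)^C$ queries, and
\item[(ii)] a non-adaptive tester that makes at most $(n/\eps)^C$ queries.
\end{enumerate}
Here $C>0$ is a universal constant.
\end{theorem}

\begin{remark}
The exponent $C$ produced by the proof is large, and we made no attempt to optimize it.
\end{remark}

The example (\ref{eq:example}) shows that the features (i) and (ii) cannot be combined.

\begin{proposition}\label{prop:lower}
There are universal constants $c,\eps_0>0$ such that for all large $n$, any tester for $\mu=\gamma_n$ and $\eps=\eps_0$ that is both one-sided and non-adaptive makes at least $e^{cn}$ queries.
\end{proposition}

Our next result concerns functions. A Borel function $F:[0,1]^n\to [0,1]$ is $\eps$-far from convex if $\int_{[0,1]^n}|F-g|\ge \eps$ for every convex $g:[0,1]^n\to [0,1]$. Testers are defined as before, a query now being an evaluation of $F$.

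\begin{theorem}\label{thm:functions}
Let $n\ge 1$ and $0<\eps\le 1/2$. Convexity of functions $F:[0,1]^n\to[0,1]$ admits a one-sided tester, and also a non-adaptive tester, each making at most $(n/\eps)^C$ queries.
\end{theorem}

All of these testers look for a negative eigenvalue in the Hessian of a smoothed function at a random point. The next theorem, which is the heart of the paper, explains why such a local inspection is enough. For a differentiable function $u$ we write
$$ D_u(x,y):=u(y)-u(x)-\langle \nabla u(x),y-x\rangle . $$
Inequalities between symmetric matrices are in the sense of quadratic forms, and $\|\cdot\|$ is the operator norm.

\begin{theorem}\label{thm:local}
Let $\mu$ be a log-concave probability measure on $\RR^n$ whose support has diameter at most one. Let $L\ge 1$ and let $u:\RR^n\to\RR$ be a $C^2$-smooth function such that for all $x,y\in\RR^n$,
$$ \nabla^2u(x)\ge -L\cdot \Id \qquad \text{and}\qquad \|\nabla^2u(x)-\nabla^2u(y)\|\le L|x-y|. $$
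Write $E$ for the set of points at which the inequality $\nabla^2u\ge \Id$ fails. Then there is a Borel subset $G$ of the support of $\mu$ with
$$ \mu(G)\ge 1-Cn^3L^6\mu(E), $$
such that $D_u(x,y)\ge 0$ for all $x,y\in G$. In particular, $u$ coincides on $G$ with a convex function, namely the supremum of its tangent planes at the points of $G$.
\end{theorem}

The testing of convexity in high dimension was initiated by Rademacher and Vempala \cite{RV}, in a model where the error is measured relative to the volume of $A$. They gave a tester with exponential complexity and showed that the natural test along random segments fails. Further negative results on natural tests are due to Blais and Bommireddi \cite{BB}. In the Gaussian model, Chen, Freilich, Servedio and Sun \cite{CFSS} studied testers that only see random samples, building on the learning algorithm of Klivans, O'Donnell and Servedio \cite{KOS}. For fixed small $\eps$, they found that the number of samples needed is $2^{\tilde\Theta(\sqrt n)}$ in general and $2^{\tilde\Theta(n)}$ in the one-sided case, where the tilde hides logarithmic factors.

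\medskip
To the best of our knowledge, no better upper bound was available for testers that choose their queries, and it was open whether polynomially many queries suffice. Chen, De, Nadimpalli, Servedio and Waingarten \cite{CDNSW} proved that one-sided testers need $n^{\Omega(1)}$ queries, and that non-adaptive testers need $n^{1/4-o(1)}$ queries. Theorem \ref{thm:sets} therefore shows that in both settings the Gaussian query complexity is $n^{\Theta(1)}$. The $L^1$ problem for functions was introduced by Berman, Raskhodnikova and Yaroslavtsev \cite{BRY}, whose tester is exponential in the dimension.

\medskip
The letters $c,C,C_0$ stand for positive universal constants, and $c,C$ need not be the same in different formulas. We write $B(p,b)$ for the closed Euclidean ball of radius $b$ centered at $p$.

\subsection{Main ideas in the proofs}

The obstacle in Theorem \ref{thm:local} is that a segment joining two typical points usually consists of atypical points. For instance, the midpoint of two independent standard Gaussian vectors lies in a ball of exponentially small Gaussian measure. It is thus conceivable that all segments along which $u$ fails to be convex pass through one tiny set $E$, where no tester will ever look.

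\medskip
We rule this out using an argument with a parallel in the work of Elboim and Klartag \cite{EK} on long lines in sets of large measure. They push a measure along long random segments in such a way that it remains comparable to the original measure at all times. In the Gaussian case the segment is $[Z,Z+cn^{-1/4}W]$, with $Z,W$ independent standard Gaussian vectors. Such an approximate needle decomposition spends little time in any given set of small measure. For their converse bounds, they use that a uniformly convex function cannot be almost constant along a long segment. Our argument has analogues of these two observations. If a random segment is long and each of its points has a law bounded by $\mu/a$, where $a$ is much larger than $\mu(E)$, then it lies mostly outside $E$. Hence $u$ is noticeably curved along it.

\medskip
Unlike in \cite{EK}, we cannot pick the direction at random, since the segment has to join points at which convexity is about to fail. We proceed by continuity. The function $w=u+\lambda|x|^2/2$ is convex for $\lambda=L$, and we decrease $\lambda$ to zero in polynomially many steps. Before each step we delete the {\it flat pairs}, those $(x,y)$ for which $D_w(x,y)$ is almost zero. If this requires the deletion of much mass, then there is a random flat pair $(X,Y)$ whose marginals are bounded by $\mu/a$, with $a$ not too small. This passage between covers and matchings is familiar from monotonicity testing \cite{FLNRRS}.

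\medskip
The segments $[X,Y]$ may still all cross $E$. We therefore match the endpoints anew, so as to minimize $\EE D_w(X,Y)$. The new pairs are still flat on average, and they are still long since $\EE(Y-X)$ is unchanged. The point of the continuity argument is that $w$ is {\it still convex} on the surviving set. This makes both endpoints gradients of convex functions of the single vector $\nabla w(X)$. The interpolation is then a generalized geodesic in the sense of Ambrosio, Gigli and Savar\'e \cite[Chapter 9]{AGS}, and McCann's Jacobian argument \cite{McCann} bounds its law by $\mu/a$ at all times. By the previous paragraph, $a$ must be small. Optimal transport also appears, in a different way, in the work of Ferreira Pinto Jr.\ \cite{FP} on testing monotonicity.

\medskip
In order to test a function we smooth it, and estimate its Hessian at random points. An eigenvector with a negative eigenvalue singles out one of the rare directions in which convexity fails. In order to test a set we apply this procedure to its Minkowski functional, which is computed from membership queries along rays, as is customary in convex optimization.

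\subsection{Extensions and open problems}

We do not know the correct exponent of $n$ in Theorem \ref{thm:sets}. A natural step would be a version of Theorem \ref{thm:local} with no smoothness parameter. Is the $L^1(\gamma_n)$ distance from $u$ to the convex functions at most a power of $n$ times the mean of the negative part of the least eigenvalue of $\nabla^2u$?

\medskip
Our results do not settle the problem in the original model of \cite{RV}. There the reference measure is the uniform measure on $A$ itself, which is not known in advance to be log-concave. We also note that Theorem \ref{thm:sets}(ii) has no fully tolerant version. By \cite{CDNSW}, for certain constants $0<\eps_1<\eps_2$ it takes $2^{\Omega(n^{1/4})}$ non-adaptive queries to distinguish Gaussian distance at most $\eps_1$ from distance at least $\eps_2$.

\section{From local to global convexity}\label{sec:local}

This section contains the proof of Theorem \ref{thm:local}. Let $\mu,u,L,E$ be as in the theorem, write $\rho$ for the density of $\mu$, and set
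$$ \ell:=\frac1{2L},\qquad \delta:=\frac{\ell^2}{4n}=\frac{1}{16nL^2}. $$

\subsection{Removing the quadratic term}

The following proposition says that a small margin of convexity can be doubled, at the price of a small set.

\begin{proposition}\label{prop:step}
Let $\lambda\ge0$ and $w(x)=u(x)+\lambda|x|^2/2$. Let $G$ be a Borel subset of the support of $\mu$, disjoint from $E$, such that
\begin{equation}\label{eq:margin}
D_w(x,y)\ge \frac{\delta}{2}|x-y|^2\qquad \text{for all } x,y\in G.
\end{equation}
Then there is a Borel set $G'\subseteq G$ with $\mu(G\setminus G')\le 4nL\mu(E)/\delta$ such that $D_w(x,y)\ge \delta|x-y|^2$ for all $x,y\in G'$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $k=\lceil L/\delta\rceil+1\le 2L/\delta$ and $w_j(x)=u(x)+j\delta|x|^2/2$. We construct sets $G_k\supseteq\dots\supseteq G_0$ such that (\ref{eq:margin}) holds for $w_j$ on $G_j$. Since $\nabla^2w_k\ge\delta\cdot\Id$ everywhere, we may take $G_k$ to be the support of $\mu$ with $E$ removed. Given $G_j$ with $j\ge1$, let $G_{j-1}$ be the set $G'$ from Proposition \ref{prop:step}. For $x,y\in G_{j-1}$,
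$$ D_{w_{j-1}}(x,y)=D_{w_j}(x,y)-\frac\delta2|x-y|^2\ge\frac\delta2|x-y|^2, $$
so the construction may continue. At its end we have $D_u\ge0$ on $G_0\times G_0$, and
\[ 1-\mu(G_0)\le \Big(1+\frac{4nLk}{\delta}\Big)\mu(E)\le \Big(1+\frac{8nL^2}{\delta^2}\Big)\mu(E)\le Cn^3L^6\mu(E). \qedhere \]
\end{proof}

For Proposition \ref{prop:step} we need two lemmas. Say that a random vector $X$ is {\it $a$-spread} if $\PP(X\in S)\le\mu(S)/a$ for every Borel set $S$. The first lemma is a greedy matching argument, and the second constructs the segments.

\begin{lemma}\label{lem:matching}
Let $G\subseteq\RR^n$ be a Borel set and let $\mathcal F\subseteq\RR^n\times\RR^n$ be open. Then there exist $a\ge0$ and a Borel set $S$ with $\mu(S)\le 2a$ such that
\begin{enumerate}
\item[(a)] no pair of points of $G\setminus S$ belongs to $\mathcal F$;
\item[(b)] if $a>0$, there are $a$-spread random vectors $X,Y\in G$ with $(X,Y)\in\mathcal F$ almost surely.
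\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:segments}
Let $w$ and $G$ be as in Proposition \ref{prop:step}, and let $X,Y\in G$ be $a$-spread random vectors. Then there is a random vector $Y'$ with the same law as $Y$ such that
$$ \EE D_w(X,Y')\le\EE D_w(X,Y), $$
and such that $X_t:=(1-t)X+tY'$ is $a$-spread for all $0\le t\le1$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:step}]
By Taylor's formula, with $v=y-x$,
\begin{equation}\label{eq:taylor}
D_w(x,y)=\int_0^1(1-t)\big\langle\nabla^2w(x+tv)v,v\big\rangle\,dt .
\end{equation}
Call the pair $(x,y)$ flat if $D_w(x,y)<\delta|x-y|^2$. If $x\in G$ and $|y-x|\le\ell$, then $\nabla^2w\ge\Id/2$ on the segment $[x,y]$, because $x\notin E$ and the Hessian is $L$-Lipschitz. In this case $D_w(x,y)\ge|x-y|^2/4$ and the pair is not flat. Hence every flat pair of points of $G$ belongs to one of the $2n$ open sets
$$ \mathcal F_e:=\big\{(x,y)\,:\,D_w(x,y)<\delta|x-y|^2,\ \ \langle y-x,e\rangle>\ell/\sqrt n\big\},\qquad e\in\{\pm e_1,\dots,\pm e_n\}, $$
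where $e_1,\dots,e_n$ is the standard basis. Apply Lemma \ref{lem:matching} to $G$ and to each $\mathcal F_e$, and let $G'$ be obtained from $G$ by removing the $2n$ resulting sets. Then $G'$ contains no flat pair. It remains to show that for each $e$, the number $a$ from the lemma satisfies
\begin{equation}\label{eq:a}
a\le L\mu(E)/\delta .
\end{equation}

Assume that $a>0$. Let $(X,Y)$ be given by Lemma \ref{lem:matching} and let $Y'$ be given by Lemma \ref{lem:segments}. The pair $(X,Y)$ is flat and $|X-Y|\le1$, so
\begin{equation}\label{eq:flat}
\EE D_w(X,Y')\le\delta .
\end{equation}
Since $Y'$ and $Y$ have the same mean,
\begin{equation}\label{eq:long}
\EE|Y'-X|^2\ge\big(\EE\langle Y'-X,e\rangle\big)^2=\big(\EE\langle Y-X,e\rangle\big)^2\ge\frac{\ell^2}{n}=4\delta .
\end{equation}
We have $\nabla^2w\ge\Id$ outside $E$, and $\nabla^2w\ge(1-2L)\Id$ on $E$. Moreover $|Y'-X|\le1$. Thus, by (\ref{eq:taylor}), (\ref{eq:long}) and the fact that $X_t$ is $a$-spread,
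$$ \EE D_w(X,Y')\ge\frac12\EE|Y'-X|^2-2L\int_0^1(1-t)\PP(X_t\in E)\,dt\ge2\delta-\frac{L\mu(E)}{a}. $$
Comparing with (\ref{eq:flat}) we obtain (\ref{eq:a}).
\end{proof}

\subsection{Construction of the segments}

\begin{proof}[Proof of Lemma \ref{lem:matching}]
Write $\mathcal F=\bigcup_{j\ge1}U_j\times V_j$ with $U_j,V_j$ open. We define Borel sets $S_j,T_j$ recursively. At step $j$ consider
$$ U_j'=(G\cap U_j)\setminus\bigcup_{i<j}S_i,\qquad V_j'=(G\cap V_j)\setminus\bigcup_{i<j}T_i. $$
Since $\mu$ has no atoms, we may choose $S_j\subseteq U_j'$ and $T_j\subseteq V_j'$ with $\mu(S_j)=\mu(T_j)$, such that either $S_j=U_j'$ or $T_j=V_j'$. Set $a=\sum_j\mu(S_j)$ and $S=\bigcup_j(S_j\cup T_j)$. For each $j$, one of the sets $G\cap U_j$ and $G\cap V_j$ is contained in $S$, which proves (a).

If $a>0$, pick the index $j$ with probability $\mu(S_j)/a$, and then pick $X$ and $Y$ according to $\mu$ conditioned on $S_j$ and on $T_j$, respectively. The sets $S_j$ are pairwise disjoint, and so are the sets $T_j$. Hence $X$ and $Y$ are $a$-spread, which proves (b).
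\end{proof}

We will use two classical facts on optimal transport. Let $\Theta$ be a bounded random vector in $\RR^n$ with a density $\sigma$.
\begin{enumerate}
\item[(B)] (Brenier \cite{Brenier}, see also \cite[Theorem 2.12]{Villani}.) For any bounded random vector $Y$ there is a convex function $\vphi:\RR^n\to\RR$ such that $\nabla\vphi(\Theta)$ has the law of $Y$. It satisfies $\EE\langle\Theta,\nabla\vphi(\Theta)\rangle\ge\EE\langle\Theta,Y\rangle$, whatever the joint law of $\Theta$ and $Y$.
\item[(M)] (McCann \cite[Theorem 4.4]{McCann}, see also \cite[Theorem 4.8]{Villani}.) If $\vphi:\RR^n\to\RR$ is convex and $\nabla\vphi(\Theta)$ has a density $q$, then almost surely
$$ \sigma(\Theta)=q\big(\nabla\vphi(\Theta)\big)\cdot\det\nabla^2\vphi(\Theta), $$
where $\nabla^2\vphi$ is the Hessian in the sense of Alexandrov.
\end{enumerate}
We also note that if a map is injective with a Lipschitz inverse on a set containing $\Theta$ almost surely, then the image of $\Theta$ has a density. Indeed, Lipschitz maps send null sets to null sets.

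\begin{proof}[Proof of Lemma \ref{lem:segments}]
By (\ref{eq:margin}), for $x,y\in G$,
\begin{equation}\label{eq:monotone}
\langle\nabla w(x)-\nabla w(y),x-y\rangle=D_w(x,y)+D_w(y,x)\ge\delta|x-y|^2 .
\end{equation}
Thus $\nabla w$ has a Lipschitz inverse on $G$. As $X$ has a density, so does the bounded random vector $\Theta:=\nabla w(X)$. Consider the finite convex function
$$ \vphi_0(\theta):=\sup_{y\in G}\big[\langle\theta,y\rangle-w(y)\big]. $$
If $x\in G$ and $\theta=\nabla w(x)$, then the supremum is attained at $y=x$, since $D_w(x,y)\ge0$ for all $y\in G$. So $x$ is a subgradient of $\vphi_0$ at $\theta$. A convex function is differentiable almost everywhere, and therefore $X=\nabla\vphi_0(\Theta)$ almost surely.

Let $\vphi_1$ be the convex function given by (B), and set $Y'=\nabla\vphi_1(\Theta)$. In the expression
$$ D_w(X,Y)=w(Y)-w(X)+\langle\Theta,X\rangle-\langle\Theta,Y\rangle, $$
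only the mean of the last term depends on the coupling. Hence $\EE D_w(X,Y')\le\EE D_w(X,Y)$.

Fix $0<t<1$. We have $X_t=\nabla\vphi_t(\Theta)$ for the convex function $\vphi_t=(1-t)\vphi_0+t\vphi_1$. Let $\Lambda$ be a Lipschitz constant for $\nabla w$ on the support of $\mu$. By (\ref{eq:monotone}) and the monotonicity of $\nabla\vphi_1$, for all $\theta,\theta'\in\nabla w(G)$ at which $\vphi_0$ and $\vphi_1$ are differentiable,
$$ \langle\nabla\vphi_t(\theta)-\nabla\vphi_t(\theta'),\theta-\theta'\rangle\ge(1-t)\,\delta\,\Lambda^{-2}|\theta-\theta'|^2 . $$
It follows that $X_t$ has a density $q_t$. Write $q_0,q_1\le\rho/a$ for the densities of $X$ and $Y'$. The determinant is log-concave on positive semi-definite matrices, so almost everywhere
$$ \det\nabla^2\vphi_t\ge(\det\nabla^2\vphi_0)^{1-t}(\det\nabla^2\vphi_1)^t . $$
Applying (M) to $\vphi_0,\vphi_1$ and $\vphi_t$, and recalling that $\sigma(\Theta)>0$, we obtain that almost surely
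$$ q_t(X_t)\le q_0(X)^{1-t}q_1(Y')^t\le\frac{\rho(X)^{1-t}\rho(Y')^t}{a}\le\frac{\rho(X_t)}{a}, $$
where the last step is the log-concavity of $\rho$. Therefore $q_t\le\rho/a$ almost everywhere, that is, $X_t$ is $a$-spread.
\end{proof}

\section{The case of functions}\label{sec:functions}

A {\it $\tau$-violation} of a function $F$ is a triple of points $x$, $y$ and $z=(1-t)x+ty$, with $0<t<1$, such that
$$ F(z)\ge(1-t)F(x)+tF(y)+\tau . $$
Both Theorem \ref{thm:sets} and Theorem \ref{thm:functions} will be deduced from the following procedure.

\begin{proposition}\label{prop:finder}
Let $0<\eps,r\le1/2$. Let $\Omega\subseteq\RR^n$ be a compact convex set of diameter at most one, and let $\mu$ be a log-concave probability measure supported in $\Omega$. There exist $\tau\ge(\eps r/n)^C$ and a randomized procedure which evaluates a Borel function $F:\RR^n\to[0,1]$ at no more than $(n/(\eps r))^C$ points, all within distance $r$ of $\Omega$. The procedure has two rounds. The first is non-adaptive and may end with an alarm, and the following hold:
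\begin{enumerate}
\item[(a)] If $\int|F-g|\,d\mu\ge\eps$ for every convex $g:\Omega\to[0,1]$, then there is an alarm with probability at least $0.99$.
\item[(b)] For any $F$, the probability that there is an alarm and yet the points evaluated in the two rounds contain no $\tau$-violation of $F$ is at most $0.01$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:functions}]
We work with the centered cube $Q=[-1/2,1/2]^n$ and extend $F$ by zero outside $Q$. Set $\beta=\eps/(8n)$, and let $\mu$ be the uniform probability measure on $\Omega=(1-\beta)Q$. After rescaling $\RR^n$ by $1/\sqrt n$, we apply Proposition \ref{prop:finder} with $r=\beta/(2\sqrt n)$ and with $\eps/2$ in place of $\eps$. All evaluations then take place in $Q$. The one-sided tester rejects if it finds a $\tau$-violation. The non-adaptive tester runs only the first round, and rejects if there is an alarm. A convex function has no violations, so the former never rejects it, and by (b) the latter rejects it with probability at most $0.01$.

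By (a) and (b), it remains to verify that a function which is $\eps$-far from convex satisfies the assumption in (a). Suppose that $g:\Omega\to[0,1]$ is convex and $\int|F-g|\,d\mu<\eps/2$. The function $\tilde g(x)=g((1-\beta)x)$ is convex from $Q$ to $[0,1]$, and on $\Omega$ we have $\tilde g\le(1-\beta)g+\beta g(0)\le g+\beta$. The total variation distance between the uniform measures on $\Omega$ and on $(1-\beta)\Omega$ is at most $n\beta$. Hence
$$ \int|g-\tilde g|\,d\mu=\int(g-\tilde g)\,d\mu+2\int(\tilde g-g)_+\,d\mu\le n\beta+2\beta\le3n\beta . $$
As the volume of $Q\setminus\Omega$ is at most $n\beta$, we get $\int_Q|F-\tilde g|<\eps/2+4n\beta=\eps$. So $F$ is not $\eps$-far from convex.
\end{proof}

We now prepare for the proof of Proposition \ref{prop:finder}. Let $W$ be a random vector whose coordinates are independent, with density proportional to $(1-t^2)^4$ on $[-1,1]$. Note that $|W|\le\sqrt n$. Define
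$$ s:=\frac{\eps r}{8\sqrt n},\qquad \alpha:=\frac\eps8,\qquad M:=C_0\Big(\frac{\sqrt n}{s}\Big)^3,\qquad h:=\frac{\alpha}{8M},\qquad \tau:=\frac{\alpha h^2}{32}, $$
where $C_0\ge1$ is a large constant, and consider the smoothed function
$$ f(x):=\EE F(x+sW)\in[0,1]. $$
The next claim is routine, and is proved in Appendix \ref{sec:A}.

\begin{claim}\label{claim:smooth}
The function $f$ is $C^2$-smooth, $\|\nabla^2f\|\le M$, and $\nabla^2f$ is $M$-Lipschitz. For any $x\in\RR^n$ and $0<\beta<1$, one can estimate $f(x)$, $\nabla f(x)$ and $\nabla^2f(x)$ from $CM^2/(\alpha^2\beta)$ non-adaptive evaluations of $F$ in $B(x,s\sqrt n)$, so that with probability at least $1-\beta$ all three errors have norm at most $\alpha/8$.
\end{claim}

Define the {\it defect} of $f$ at a point $x\in\Omega$ by
\begin{equation}\label{eq:defect}
d(x):=\max\Big\{\max_{|v|=1}\big[-\langle\nabla^2f(x)v,v\rangle\big],\ \ \max_{y\in\Omega}\big[f(x)+\langle\nabla f(x),y-x\rangle-1\big]\Big\}.
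\end{equation}
The second term accounts for the requirement that the convex function be bounded by one on all of $\Omega$. The following two lemmas say that a defect is easy to find, and that it leads to a violation.

\begin{lemma}\label{lem:defect}
Assume that $F$ is as in part (a) of Proposition \ref{prop:finder}, and let $X$ have law $\mu$ and be independent of $W$. Then, with $\xi:=c\,\alpha^7/(n^3M^6)$,
$$ \PP\big(|F(X+sW)-F(X)|\ge\eps/4\big)\ge\eps/4\qquad\text{or}\qquad\PP\big(d(X)>\alpha\big)\ge\xi . $$
\end{lemma}

\begin{proof}
Suppose that both inequalities fail. The failure of the first gives
$$ \int|F-f|\,d\mu\le\EE|F(X+sW)-F(X)|\le\eps/2. $$
Fix $x_0\in\Omega$ and apply Theorem \ref{thm:local} to $u(x)=f(x)/\alpha+|x-x_0|^2$, with $L=M/\alpha$. We have $\nabla^2u\ge\Id$ wherever $d\le\alpha$, so $\mu(E)\le\xi$. Remove from the resulting set $G$ all points with $d>\alpha$. If the constant $c$ in the definition of $\xi$ is small enough, then still $\mu(G)\ge1-\alpha$.

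Let $g_0$ be the supremum of the tangent planes of $\alpha u=f+\alpha|x-x_0|^2$ at the points of $G$. It is convex and equals $\alpha u$ on $G$. The tangent plane of $f$ at a point of $G$ is at most $1+\alpha$ on $\Omega$, and any tangent plane of $\alpha|x-x_0|^2$ is at most $\alpha$ on $\Omega$. Hence $g=\max\{g_0,0\}/(1+2\alpha)$ is a convex function from $\Omega$ to $[0,1]$. On $G$ we have $f\le g_0\le f+\alpha$, and consequently $|f-g|\le2\alpha$. Therefore
$$ \int|F-g|\,d\mu\le\eps/2+2\alpha+\alpha<\eps, $$
a contradiction.
\end{proof}

\begin{lemma}\label{lem:triple}
Let $x\in\Omega$.
\begin{enumerate}
\item If $|v|=1$ and $\langle\nabla^2f(x)v,v\rangle\le-\alpha/4$, then the points $x-hv$, $x+hv$ and $x$ form a $2\tau$-violation of $f$.
\item If $y\in\Omega$ and $f(x)+\langle\nabla f(x),y-x\rangle\ge1+\alpha/4$, then the points $x$, $y$ and $(1-h)x+hy$ form a $2\tau$-violation of $f$.
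\end{enumerate}
\end{lemma}

\begin{proof}
Recall that $Mh=\alpha/8$. In the first case, the second derivative of $t\mapsto f(x+tv)$ is at most $-\alpha/8$ for $|t|\le h$. So $f(x)$ exceeds the average of $f(x\pm hv)$ by at least $\alpha h^2/16=2\tau$. In the second case, since $|y-x|\le1$ and $f(y)\le1$,
$$ f\big((1-h)x+hy\big)\ge f(x)+h\langle\nabla f(x),y-x\rangle-\frac{Mh^2}2\ge(1-h)f(x)+hf(y)+\frac{\alpha h}4-\frac{\alpha h}{16}, $$
and $3\alpha h/16\ge2\tau$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finder}]
We may assume that $\xi\le\eps/4$. In the first round we draw $m=\lceil6/\xi\rceil$ independent copies of $(X,W)$, and perform two checks for each copy.

First, with $T=8/\eps$, we evaluate $F$ at the four collinear points
$$ X+(1-T)sW,\qquad X,\qquad X+sW,\qquad X+TsW, $$
and raise an alarm if $|F(X+sW)-F(X)|\ge\eps/4$. In this case the four points contain a $\tau$-violation. Indeed, $X+sW=(1-1/T)X+(1/T)(X+TsW)$. So if $F(X+sW)-F(X)\ge\eps/4$, the last three points violate convexity by at least $\eps/4-1/T=\eps/8\ge\tau$. For the opposite sign we use the first three points.

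Second, we estimate $f$ and its derivatives at $X$ by Claim \ref{claim:smooth}, with $\beta=1/(200m)$. We substitute the estimates into (\ref{eq:defect}), and raise an alarm if the result exceeds $\alpha/2$. With probability at least $0.995$ the estimates are accurate for all $m$ copies. On this event, each expression in square brackets in (\ref{eq:defect}) is estimated to within $\alpha/4$, and in particular any copy with $d(X)>\alpha$ causes an alarm. Since $(1-\xi)^m\le e^{-6}<0.005$, part (a) follows from Lemma \ref{lem:defect}.

The second round is needed only when the second check raised an alarm at some point $X$. Take the vector $v$ or the point $y$ at which the estimated maximum is attained, and let $x',y'$ and $z'=(1-t)x'+ty'$ be the corresponding triple from Lemma \ref{lem:triple}. If the estimates are accurate, this triple is a $2\tau$-violation of $f$. For a fresh copy of $W$, the random variable
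$$ F(z'+sW)-(1-t)F(x'+sW)-tF(y'+sW) $$
then has mean at least $2\tau$. As it is at most one, it is at least $\tau$ with probability at least $\tau$. We evaluate it for $\lceil6/\tau\rceil$ independent copies of $W$, and fail to find a $\tau$-violation with probability at most $e^{-6}$. This proves (b).

All evaluated points are within distance $\max\{Ts\sqrt n,\,h+s\sqrt n\}\le r$ of $\Omega$. Finally, $M$, $1/\xi$ and $1/\tau$ are bounded by $(n/(\eps r))^C$, and hence so is the number of evaluations.
\end{proof}

\section{The case of sets}\label{sec:sets}

\subsection{Upper bounds}

Here we prove Theorem \ref{thm:sets}. The problem is invariant under affine maps, so we assume that $\mu$ has mean zero and identity covariance. Its one-dimensional marginals then have densities bounded by one \cite[Lemma 5.5]{LV}. Set
$$ R:=\sqrt{8n/\eps},\qquad B:=B(0,R),\qquad A':=A\cap B,\qquad \eta:=\frac{\eps^2}{5000n},\qquad b_0:=\frac{\eps}{400(n+1)^2}. $$
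By Markov's inequality, $\mu(B)\ge1-\eps/8$. If $A$ is $\eps$-far from convex then $\mu(A)\ge\eps$, and so $\mu(A')\ge7\eps/8$. A query to $A'$ costs at most one query to $A$, and from now on all queries are made to $A'$.

Write $\rho$ for the density of $\mu$ and consider the convex function $H=\log(\sup\rho/\rho)$, with values in $[0,\infty]$. Call a point $p$ {\it good} if $H(p)\le200n/\eps$. We need two claims in order to choose a center for the Minkowski functional.

\begin{claim}\label{claim:contract}
We have $\int H\,d\mu\le n$. If $p$ is good, then for every Borel set $S$,
$$ \mu\big((1-3\eta)S+3\eta p\big)\ge(1-\eps/8)\,\mu(S). $$
\end{claim}

\begin{proof}
By log-concavity and a change of variables, for $0<t<1$ and any $p$ with $\rho(p)>0$,
$$ \mu\big((1-t)S+tp\big)\ge(1-t)^n\int_Se^{t(H(x)-H(p))}\,d\mu(x). $$
Take $S=\RR^n$, let $H(p)$ tend to zero and use Jensen's inequality. This gives $t\int H\,d\mu\le-n\log(1-t)$, and the first assertion follows as $t\to0$. For the second take $t=3\eta$, and note that $(1-t)^ne^{-tH(p)}\ge1-t(n+H(p))\ge1-\eps/8$.
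\end{proof}

\begin{claim}\label{claim:simplex}
Assume that $\mu(A')\ge\eps/2$. Let $x_0,\dots,x_n$ be independent samples from $\mu$ conditioned on $A'$, and let $p$ be their average. Then $x_0$ is good with probability at least $0.99$. With probability at least $0.98$, the point $p$ is good and $B(p,b_0)$ is contained in the convex hull of $x_0,\dots,x_n$.
\end{claim}

\begin{proof}
By convexity and Claim \ref{claim:contract} we have $\EE H(p)\le\EE H(x_0)\le2n/\eps$. So each of $p$ and $x_0$ is good with probability at least $0.99$. By the bound on the marginals, the probability that $x_i$ is within distance $(n+1)b_0$ of the hyperplane through the other $n$ points is at most $4(n+1)b_0/\eps=0.01/(n+1)$. If this happens for no $i$, then the distance from $p$ to each of these hyperplanes is at least $b_0$.
\end{proof}

The next lemma is the counterpart of Proposition \ref{prop:finder} for sets. We say that a set $K$ is {\it consistent} if it agrees with $A'$ at every point that was queried.

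\begin{lemma}\label{lem:gauge}
Let $p\in B$ and $0<b\le1$. There is a procedure that makes at most $(n/(\eps b))^C$ queries in two rounds. The first round is non-adaptive and may end with an alarm, and the following hold:
\begin{enumerate}
\item[(a)] If $A$ is $\eps$-far from convex and $p$ is good, then there is an alarm with probability at least $0.99$.
\item[(b)] For any $A$, the probability that there is an alarm and yet, after both rounds, some convex set $K\supseteq B(p,b)$ is consistent, is at most $0.01$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:sets}]
(i) Query $\lceil Cn/\eps\rceil$ samples from $\mu$, and accept if fewer than $n+1$ of them lie in $A'$. Otherwise let $p$ be the average of the first $n+1$ that do, and run the procedure of Lemma \ref{lem:gauge} with $b=b_0$. Let $K$ be the convex hull of all queried points that lie in $A'$. Reject if and only if $K$ contains a queried point that does not lie in $A'$. Such a point belongs to $B$, hence it is outside $A$, and so a convex set is never rejected.

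Suppose that $A$ is $\eps$-far from convex. With probability at least $0.99$ there are enough samples in $A'$. By Claim \ref{claim:simplex}, except with probability $0.02$, the point $p$ is good and $K\supseteq B(p,b_0)$. If the tester accepts, then $K$ is consistent. By the two parts of Lemma \ref{lem:gauge}, the tester therefore rejects with probability at least $0.95$.

(ii) Query $\lceil C/\eps\rceil$ samples from $\mu$. Around each sample that lies in $B$, run the first round of Lemma \ref{lem:gauge} with $b=3\eta b_0$. All of these queries are non-adaptive. Accept if the proportion of the samples that lie in $A'$ is less than $3\eps/4$. Otherwise let $p$ be the first sample in $A'$, and reject if and only if there was an alarm around $p$.

If $A$ is $\eps$-far from convex, then by Chebyshev's inequality the proportion is at least $3\eps/4$ with probability at least $0.99$. By Claim \ref{claim:simplex} and Lemma \ref{lem:gauge}(a), the tester rejects with probability at least $0.97$.

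Now let $A$ be convex. If $\mu(A')<\eps/2$, then the tester accepts with probability at least $0.99$, again by Chebyshev's inequality. Otherwise Claim \ref{claim:simplex} shows that there exists a good point $p_0$ with $B(p_0,b_0)\subseteq A'$. Every point of $(1-3\eta)A'+3\eta p_0$ is the center of a ball of radius $b$ contained in $A'$. By Claim \ref{claim:contract}, a sample from $\mu$ conditioned on $A'$ is such a point with probability at least $1-\eps/8\ge15/16$. For such a center, Lemma \ref{lem:gauge}(b) with $K=A'$ bounds the probability of an alarm by $0.01$. So the tester accepts with probability at least $0.9$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gauge}]
Let $\mu_B$ be the measure $\mu$ conditioned on $B$, which is log-concave. After rescaling $\RR^n$ by $1/(2R)$, we will use Proposition \ref{prop:finder} for $\Omega=B$ and $\mu_B$, with $r=1/2$ and with $\eps':=b\eta\eps/(24R)$ in place of $\eps$. In the original coordinates, all evaluated points lie in $2B\subseteq B(p,3R)$. Let $\tau$ be given by that proposition, and set
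$$ \zeta:=\frac{b^2\min\{\eta,\tau\}}{9R}. $$

For a unit vector $\theta$, let $t(\theta)$ be the least positive integer multiple $t$ of $\zeta$ for which $p+t\theta\notin A'$. Define $N(p)=0$, and for $x\ne p$,
$$ N(x):=\frac{|x-p|}{\max\{t(\theta),b\}},\qquad\text{where}\quad\theta=\frac{x-p}{|x-p|}. $$
This Borel function is positively homogeneous with respect to the center $p$. It can be evaluated at a given point by $\lceil2R/\zeta\rceil+1$ non-adaptive queries. Let $F:=\min\{1,bN/(3R)\}$, which equals $bN/(3R)$ on $2B$. Say that $x\in B$ is a {\it mismatch} if either $x\in A'$ and $N(x)>1+\eta$, or else $x\notin A'$ and $N(x)<1-\eta$.

Our procedure runs Proposition \ref{prop:finder} on $F$. In the first round it also draws $\lceil40/\eps\rceil$ samples from $\mu_B$, queries them, evaluates $N$ at them, and raises an alarm if one of them is a mismatch. The total number of queries is at most $(n/(\eps b))^C$.

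Let us prove (b). Suppose that a convex set $K\supseteq B(p,b)$ is consistent. Write $t_K$ and $N_K$ for its radial function and its Minkowski functional with respect to $p$. In each direction that was examined we have $p+t(\theta)\theta\notin K$ and $p+(t(\theta)-\zeta)\theta\in K$, and so
$$ \max\{b,\,t(\theta)-\zeta\}\le t_K(\theta)\le t(\theta). $$
Hence, at every point at which $N$ was evaluated,
$$ |N-N_K|\le\frac{3R\zeta}{b^2}=\frac{\min\{\eta,\tau\}}{3}. $$
Since $N_K\le1$ on $K$ and $N_K\ge1$ outside $K$, no mismatch was observed. Since $N_K$ is convex and $b\le3R$, the evaluated points contain no $\tau$-violation of $F$. Now (b) follows from Proposition \ref{prop:finder}(b).

We move on to (a). If the set of mismatches has $\mu$-measure at least $\eps/8$, then one is found with probability at least $1-e^{-5}>0.99$. Assume that its measure is smaller. It suffices to check that $F$ satisfies the assumption of Proposition \ref{prop:finder}(a). If it does not, then there is a convex function $g$ on $B$ with
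$$ \int_B|N-g|\,d\mu\le\frac{3R\eps'}{b}=\frac{\eta\eps}{8}. $$
Consider the convex set $K=\{x\in B:g(x)\le1\}$. Any point of $A\triangle K$ lies outside $B$, or is a mismatch, or satisfies $|N-g|\ge\eta$, or satisfies $|N-1|\le\eta$. Each of the first three sets has measure at most $\eps/8$. As for the fourth, let $S=\{N\le1+\eta\}$. By homogeneity, $N<1-\eta$ on $(1-3\eta)S+3\eta p$, and so Claim \ref{claim:contract} gives $\mu(|N-1|\le\eta)\le\eps/8$. Altogether $\mu(A\triangle K)\le\eps/2$, which is impossible since $A$ is $\eps$-far from convex.
\end{proof}

\subsection{Lower bound for one-sided non-adaptive testers}

The next proof uses the Gaussian segments of \cite{EK} directly. Hiding the concave directions of a quadratic form from a non-adaptive tester is in the spirit of the lower bound of Belovs, Blais and Bommireddi \cite{BBB} for functions on grids.

\begin{proof}[Proof of Proposition \ref{prop:lower}]
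Let $Q(x)=|x|^2-2|P_Vx|^2$, so that $A_V=\{Q\le n-2k\}$ is the set in (\ref{eq:example}). We first show that it is far from convex. Let $Z$ and $W$ be independent standard Gaussian vectors in $\RR^n$ and in $V$, respectively, and let $r=n^{-1/4}$. Then
$$ Q(Z\pm rW)=Q(Z)\mp2r\langle Z,W\rangle-r^2|W|^2 . $$
As $n\to\infty$, the variable $(Q(Z)-n+2k)/\sqrt{2n}$ tends in law to a standard Gaussian, while $r\langle Z,W\rangle/\sqrt n\to0$ and $r^2|W|^2/\sqrt n\to1/4$ in probability. So for large $n$, with probability at least $c$ we have $Z\notin A_V$ and both $Z+rW\in A_V$ and $Z-rW\in A_V$. On this event, for any convex set $K$, one of the three points lies in $A_V\triangle K$. The density of $Z\pm rW$ with respect to $\gamma_n$ has second moment $(1-r^4)^{-k/2}\le C$. By the Cauchy--Schwarz inequality $c\le C\sqrt{\gamma_n(A_V\triangle K)}$. Thus $A_V$ is $\eps_0$-far from convex for every $V$.

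Now choose $V$ uniformly at random, and let $x_1,\dots,x_q$ be the queries of a non-adaptive tester. They are independent of $V$. By concentration of measure on the sphere (e.g., \cite[Lemma 5.3.2]{Vershynin}), for any fixed vector $v$ we have $\PP(Q(v)<0)\le2e^{-cn}$. Hence, except with probability $2q^2e^{-cn}$, we have $Q(x_i-x_j)\ge0$ for all $i,j$. In this case every convex combination satisfies
$$ Q\Big(\sum_ia_ix_i\Big)=\sum_ia_iQ(x_i)-\frac12\sum_{i,j}a_ia_jQ(x_i-x_j)\le\sum_ia_iQ(x_i). $$
The convex hull of the queries that lie in $A_V$ is then contained in $A_V$. It is a convex set that yields the same answers as $A_V$, and so a one-sided tester has to accept. It follows that $2q^2e^{-cn}\ge2/3$.
\end{proof}

\appendix

\section{Proof of Claim \ref{claim:smooth}}\label{sec:A}

\begin{proof}[Proof of Claim \ref{claim:smooth}]
The density of $W$ is $\kappa(w)=\prod_i\psi(w_i)$, where $\psi(t)=c(1-t^2)_+^4$ is $C^3$-smooth and compactly supported. For a multi-index $\nu$ with $|\nu|\le3$,
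\begin{equation}\label{eq:derivative}
\partial^\nu f(x)=(-s)^{-|\nu|}\int_{\RR^n}F(x+sw)\,\partial^\nu\kappa(w)\,dw=(-s)^{-|\nu|}\,\EE\Big[F(x+sW)\frac{\partial^\nu\kappa(W)}{\kappa(W)}\Big].
\end{equation}
At most three factors of $\kappa$ are differentiated, so $\int|\partial^\nu\kappa|\le C$ and $|\partial^\nu f|\le Cs^{-|\nu|}$. Summing the squares of the entries, we see that the Hilbert--Schmidt norm of $\nabla^jf$ is at most $C(\sqrt n/s)^j\le M$ for $j=2,3$, provided that $C_0$ is large enough. This proves the first part.

The functions $(\psi')^2/\psi$ and $(\psi'')^2/\psi$ are bounded on $(-1,1)$. Hence $\EE(\partial^\nu\kappa(W)/\kappa(W))^2\le C$ for $|\nu|\le2$. Replace the expectation in (\ref{eq:derivative}) by the average over $k$ independent copies of $W$, using the same copies for all such $\nu$. There are at most $3n^2$ entries to estimate, so the expected sum of the squared errors is at most $Cn^2/(s^4k)\le CM^2/k$. By Markov's inequality, for $k=\lceil CM^2/(\alpha^2\beta)\rceil$ this sum is at most $(\alpha/8)^2$ with probability at least $1-\beta$.
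\end{proof}

\end{document}
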